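# The Brauer–Manin obstruction on diagonal cubic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colliot-Thélène, Kanevsky and Sansuc conjectured that the Brauer–Manin obstruction is the only obstruction to the Hasse principle for diagonal cubic surfaces. We prove this for every such surface over a number field containing no primitive cube root of unity, assuming that Ш$[3^\infty]$ is finite for the curves $X^3+Y^3=nZ^3$ of Selmer corank one over quadratic extensions. Over $\mathbb Q$, for 100% of diagonal cubic surfaces and for all diagonal cubic forms in at least five variables, we need this finiteness only over $\mathbb Q$ itself. There it is a case of a recently announced converse theorem.

## 1. Introduction

Let $k$ be a number field and $\omega$ a primitive cube root of unity. Consider
$$V:\ ax_1^3+bx_2^3=cx_3^3+dx_4^3,\qquad a,b,c,d\in k^*.$$
Cassels and Guy [CG] showed that $V$ can fail the Hasse principle. In 1987, Colliot-Thélène, Kanevsky and Sansuc [CKS] conjectured, for $k=\mathbb Q$, that $V(\mathbb A_k)^{\rm Br}\ne\emptyset$ implies $V(k)\neq\emptyset$. Write $E_n$ for the elliptic curve $X^3+Y^3=nZ^3$.

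### Previous results

Selmer [Se] proved the Hasse principle when one of $ab/cd$, $ac/bd$, $ad/bc$ is a cube. Heath-Brown [HB] and Basile–Fisher [BF] treated special families conditionally.

The strongest general result I know is Swinnerton-Dyer's [SD]. He assumes that $\omega\notin k$ and that Ш$(E_n)$ is finite over all quadratic extensions of $k$. He proves the Hasse principle for $V$ under additional local conditions. For example, it suffices to have two primes not above 3, one dividing only $a$ and the other only $c$. Under the same finiteness hypothesis he deduces the Hasse principle for diagonal cubic threefolds. Sato [Sa] added further cases. These criteria concern surfaces on which the Brauer–Manin obstruction vanishes for local reasons.

Unconditionally, diagonal cubic forms over $\mathbb Q$ in at least seven variables have nontrivial zeros [Ba].

### New results

For a number field $F$, consider the following statement.

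> **Fin($F$).** If $n\in F^*$ and $\mathrm{Sel}_{3^\infty}(E_n/F)$ has corank one, then Ш$(E_n/F)[3^\infty]$ is finite.

**Theorem A.** *Suppose that $\omega\notin k$ and that* Fin($k'$) *holds for the quadratic extensions $k'$ of $k$. Then every diagonal cubic surface $V/k$ with $V(\mathbb A_k)^{\rm Br}\neq\emptyset$ has a $k$-point.*

Thus a weak form of Swinnerton-Dyer's hypothesis implies the whole conjecture, with no condition on the coefficients.

For $k=\mathbb Q$, say that a prime $p\ne3$ has *type I* if exactly three of $v_p(a),\dots,v_p(d)$ are congruent modulo 3. Say that it has *type II* if they fall into two classes modulo 3, with two in each.

**Theorem B.** *Assume only* Fin($\mathbb Q$).

1. *If $V/\mathbb Q$ has two primes of type I, at least one of them $\equiv2\pmod 3$, then $V$ satisfies the Hasse principle. This covers 100% of integer quadruples $(a,b,c,d)$, ordered by height.*
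2. *If $V/\mathbb Q$ has a prime $p\equiv2\pmod3$ of type II and $V(\mathbb A_{\mathbb Q})^{\rm Br}\ne\emptyset$, then $V(\mathbb Q)\neq\emptyset$.*
3. *Every diagonal cubic form over $\mathbb Q$ in at least five variables satisfies the Hasse principle.*

Fin($\mathbb Q$) is a special case of the Selmer converse theorem for elliptic curves over $\mathbb Q$ announced in [OA]. I have not verified that work. Granting it, Theorem B is unconditional. Other Hasse principles are deduced from such results in [HP]. The theorems of [SD] cannot simply be combined with [OA], because they require finiteness over quadratic fields.

Both theorems follow from Theorem C in §3, which is unconditional. We prove nothing about fields containing $\omega$, or about weak approximation.

### Method

As in [HB, BF, SD], we seek $t\in k^*$ such that both curves
$$C_1^t:\ ax_1^3+bx_2^3=ty_1^3,\qquad C_2^t:\ cx_3^3+dx_4^3=ty_2^3$$
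have rational points.

The key idea is taken from Kazalicki [Ka]. One does not shrink the Selmer group. Instead, one uses governing fields to choose a twist for which the given torsor spans the radical of the Cassels–Tate pairing, modulo torsion. These governing fields are due to Smith [Sm1], and to Koymans–Smith [KS] for cubic twists. Harpaz [Ha] and Morgan [Mo] varied the pairing to find points on Kummer varieties.

Here two pairings must be controlled together, and they vary in the same way. We show that one value of their difference is the Brauer–Manin obstruction (§3). We then deliberately insert a cubic character into both dual Selmer groups and control its pairings by a second-order variation (§6). The use of second differences is inspired by [Sm2]. We obtain them from first differences on an abelian surface.

## 2. Preliminaries

Throughout, $\omega\notin k$, $K=k(\omega)$, $G=G_k$, and $\rho=1-\omega$. Write $k^*/3=k^*/k^{*3}=H^1(k,\mu_3)$. For $n\in k^*$ put $n_\sigma=\sigma(\sqrt[3]n)/\sqrt[3]n$, and for $g\in G_K$ write $n_g=\omega^{n(g)}$. Coboundaries are denoted by $\partial$. We identify $\frac13\mathbb Z/\mathbb Z$ with $\mathbb F_3$.

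An *inert prime* is a prime $q\nmid 3$ of $k$ that is inert in $K$. At such a prime all units are cubes, $\mu_3(k_q)=1$, and Frobenius acts by $-1$ on the order 3 quotient of inertia. In particular, cubic characters are unramified at $q$. By Chebotarev's theorem, every element of the Galois group of an abelian 3-extension of $k$ is the Frobenius of infinitely many inert primes.

### The Cassels–Tate pairing

We use the following standard properties [Ca; Fi; Mi, I.6; PS]. Selmer classes are paired through their images in Ш.

**(CT1)** The pairing satisfies $\langle\pi x,y\rangle=\langle x,\pi^\vee y\rangle$ and is additive on products. For an elliptic curve it is alternating, and its kernel is the maximal divisible subgroup.

**(CT2)** Let $\phi:E\to E'$ be an isogeny of elliptic curves with dual $\phi'$. An element of Ш$(E)$ lies in $\phi'$Ш$(E')$ if and only if it is orthogonal to Ш$(E)[\phi]$.

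**(CT3)** Let $X,Y$ be Selmer cocycles with values in $J[3]$ and $J^\vee[3]$. Choose a cochain $f$ with values in $J[9]$ and $3f=X$. Choose a 2-cochain $\epsilon$ with values in $\bar k^*$ and $\partial\epsilon=\partial f\cup Y$. At each place choose a cocycle $X_v$ with $3X_v=X$ that is a coboundary in $J(\bar k_v)$. Then
$$\langle X,Y\rangle=\sum_v{\rm inv}_v\big((f-X_v)\cup Y-\epsilon\big).$$
Cup products use the Weil pairing $e_3$. In particular, restriction to $K$ doubles the pairing.

**(CT4)** Let $C$ be a genus one curve with Jacobian $E$ and an adelic point $(Q_v)$. Suppose that $\xi\in$ Ш$(E)$ and $\mathcal B\in{\rm Br}\,C$ have the same image in $H^1(k,{\rm Pic}\,\bar C)$. Then $\langle [C],\xi\rangle=\pm\sum_v{\rm inv}_v\mathcal B(Q_v)$, with a universal sign.

### Cubic twists

A *$\mu_3$-variety* is an abelian variety $J/k$ with a Galois-equivariant action of $\mathbb Z[\omega]$ on $J_{\bar k}$. We let $\omega$ act on $J^\vee$ as $(\omega^{-1})^\vee$, so that the Weil pairings are $\mu_3$-invariant.

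The twist $J^u$ is $J(\bar k)$ with $\sigma$ acting as $u_\sigma\sigma$. Then $J^u[\rho]=J[\rho]$ and $(J^u)^\vee=(J^\vee)^u$. Put
$${\rm Sel}(J)=\ker\Big(H^1(k,J[\rho])\to\prod_vH^1(k_v,J)\Big).$$
At a prime $v\nmid3$ of good reduction, the local condition is that the class be unramified.

**Lemma 1.** *Let $J=J_0^n$, where $J_0$ has good reduction at $v\nmid3$ and $3\nmid v(n)$. An unramified class in $H^1(k_v,J[\rho])$ that dies in $H^1(k_v,J)$ is zero.*

*Proof.* Since $J(k_v)\otimes\mathbb Q_3/\mathbb Z_3=0$, a representing cocycle is $\partial Q$ with $Q\in J[3^\infty]$. It vanishes on inertia, so inertia fixes $Q$. Inertia acts on $J[3^\infty]$ through a surjection onto $\mu_3$. Hence $Q\in J[\rho]$. ∎

Give $E_1$ the origin $(1:-1:0)$ and the action $\zeta(X:Y:Z)=(\zeta X:\zeta Y:Z)$. Then $E_n=E_1^n$. The point $R=(0:1:1)\in E_1(k)$ has order 3, and $\zeta\mapsto(\zeta-1)R$ identifies $\mu_3$ with $E_n[\rho]$.

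Let $\phi:E_n\to E'_n=E_n/E_n[\rho]$ be the quotient map, with dual $\phi'$. Then $\ker\phi'=E_n'[\rho]=\mathbb Z/3$, generated by $\phi(R)$. The group $G_K$ acts trivially on $E_1[3]$, and also on $E_1'[3]$ because $E'_1\cong E_1$ over $K$. Write
$${\rm Sel}(n)={\rm Sel}(E_n)\subset k^*/3,\qquad {\rm Sel}'(n)={\rm Sel}(E'_n)\subset H^1(k,\mathbb Z/3).$$
Let $\langle\ ,\ \rangle_n$ be the pairing on ${\rm Sel}(n)$ and ${\rm Rad}(n)$ its radical. The cocycle $n_\sigma$ equals $\partial R$ in $E_n(\bar k)$, so $n\in{\rm Rad}(n)$.

Let $L_v(n)\subset k_v^*/3$ be the local condition for ${\rm Sel}(n)$. Its annihilator under local duality is the local condition for ${\rm Sel}'(n)$. For finite $v\nmid3$, the group $L_v(n)$ consists of the unit classes if $3\mid v(n)$. Otherwise Lemma 1 shows that it is generated by $n$.

Put $r_v(n)=\dim L_v(n)-\dim\mu_3(k_v)$. For finite $v\nmid 3$, this is 1 if $v$ is inert and $3\nmid v(n)$, and is 0 otherwise. The Greenberg–Wiles formula [NSW, 8.7.9] gives
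$$\dim{\rm Sel}(n)-\dim{\rm Sel}'(n)=\sum_vr_v(n)-1.\tag{1}$$

## 3. The Brauer class

Put
$$\alpha=b/a,\quad\beta=d/c,\quad\delta=ab/cd,\quad A=abt,\quad B=cdt.$$
The Jacobians of $C_1^t$ and $C_2^t$ are $E_A$ and $E_B$. Fix cube roots $\theta,\theta'$ of $\alpha,\beta$. For $i,j\in\mathbb F_3$ consider the flexes
$$M_i=(\omega^i\theta:-1:0)\in C_1^t,\qquad M'_j=(\omega^j\theta':-1:0)\in C_2^t.$$

The map $\omega^i\mapsto[M_i-M_0]$ is an isomorphism $\mu_3\to E_A[\rho]$, and it sends $\alpha$ to the class of the torsor $C_1^t$. It agrees with our earlier identification up to sign, which affects neither Selmer groups nor pairings. So $C_1^t$ is everywhere locally soluble if and only if $\alpha\in{\rm Sel}(A)$. The same holds for $C_2^t$, $\beta$ and $B$.

Let $Z$ be $C_1^t\times C_2^t$ with the nine points $(M_i,M_j')$ removed. Define
$$\psi:Z\to V,\qquad \psi=(x_1y_2:x_2y_2:x_3y_1:x_4y_1).$$

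**Proposition 2.** *There is a class $\mathcal A\in{\rm Br}\,V$, independent of $t$, with the following properties.*

1. *It becomes constant over any extension of $k$ in which $\alpha\beta$ is a cube.*
2. *If $\alpha,\beta\in{\rm Sel}(A)\cap{\rm Sel}(B)$, then for all choices of $Q_v\in Z(k_v)$,*
$$\sum_v{\rm inv}_v\,\mathcal A(\psi Q_v)=\pm\big(\langle\alpha,\beta\rangle_A-\langle\alpha,\beta\rangle_B\big).$$

*The construction is compatible with finite extensions of $k$.*

*Proof.* Let $\Lambda_{ij}\subset \bar V$ be the line $x_1+\omega^i\theta x_2=x_3+\omega^j\theta'x_4=0$. The sum of these lines over $i$, or over $j$, has the hyperplane class $h$. Put
$$D_r=\sum_{i+j=r}\Lambda_{ij},\qquad D'_r=\sum_{i-j=r}\Lambda_{ij}.$$
The four affine lines through a point of $\mathbb F_3^2$ cover that point four times and every other point once. Hence $D_{i+j}+D'_{i-j}\sim3\Lambda_{ij}+h$, and so
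$$D_{2s}-D_0\sim3(\Lambda_{ss}-\Lambda_{00}).$$

For $\sigma\in G$ define $s=s(\sigma)$ by $\sigma(\theta\theta')=\omega^{-s}\theta\theta'$. Then $\sigma D_0=D_{2s}$. The class $\xi_\sigma=[\Lambda_{ss}-\Lambda_{00}]$ satisfies $3\xi_\sigma=[\sigma D_0-D_0]$. Since ${\rm Pic}\,\bar V$ is torsion-free, $\xi$ is a cocycle. Choose $\mathcal A$ mapping to $\xi$ under the surjection ${\rm Br}\,V\to H^1(k,{\rm Pic}\,\bar V)$.

If $\alpha\beta$ is a cube, some $D_r$ is Galois stable. Then $\xi$ is the coboundary of $[D_0-D_r]/3$. This proves the first assertion.

The preimage under $\psi$ of the nine lines is given by $y_1y_2=0$. The curve $M_i\times C_2^t$ maps to a point that lies on $\Lambda_{i0},\Lambda_{i1},\Lambda_{i2}$ and on none of the other six lines. The form $(x_1+\omega^i\theta x_2)y_2$ vanishes to order 3 along this curve, so each of the three multiplicities is 1. By symmetry,
$$\psi^*\Lambda_{ij}=M_i\times C_2^t+C_1^t\times M_j'.$$

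Therefore $\psi^*\xi={\rm pr}_1^*\xi_1+{\rm pr}_2^*\xi_2$, where $\xi_i$ is the image of $(\alpha\beta)^{-1}\in H^1(k,\mu_3)$ in $H^1(k,{\rm Pic}\,\bar C_i^t)$. Lift $\xi_i$ to $\mathcal B_i\in{\rm Br}\,C_i^t$. Since $\bar k[Z]^*=\bar k^*$, the Hochschild–Serre sequence shows that $\psi^*\mathcal A-{\rm pr}_1^*\mathcal B_1-{\rm pr}_2^*\mathcal B_2$ is constant. By (CT4), the sum of invariants is
$$\pm(\langle\alpha,\alpha\beta\rangle_A+\langle\beta,\alpha\beta\rangle_B).$$
Both pairings are alternating, so the second assertion follows. ∎

We consider only adelic points $P=(P_v)$ of $V$ for which every $t_v=(ax_1^3+bx_2^3)(P_v)$ is nonzero. Any adelic point can be moved to such a point without changing the values of $\mathcal A$. Each $t_v$ is defined modulo cubes. We call $P$:

- *even* if $\sum_v\big(\dim L_v(abt_v)-\dim L_v(cdt_v)\big)$ is even;
- *separated* if, for some $v$, either $\beta\notin L_v(abt_v)$ or $\alpha\notin L_v(cdt_v)$.

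Only primes above 3, and primes at which some coefficient is not a unit, contribute to this sum.

**Theorem C.** *Suppose that $\alpha,\beta$ are independent in $k^*/3$ and that $\delta$ is not a cube. Suppose that $V$ has an even adelic point that is either separated or orthogonal to $\mathcal A$. Then there is $t\in k^*$ such that:*

- *$E_A$ and $E_B$ both have $3^\infty$-Selmer corank one;*
- *$C_1^t$ and $C_2^t$ are everywhere locally soluble, and their classes lie in the maximal divisible subgroups of* Ш$(E_A)[3^\infty]$ *and* Ш$(E_B)[3^\infty]$.

*In particular,* Fin($k$) *implies $V(k)\ne\emptyset$.*

For the last sentence, note that Fin($k$) makes both torsors trivial. Their rational points have $y_i\ne0$ because $\alpha$ and $\beta$ are not cubes, so $\psi$ gives a point of $V$. The rest of Theorem C is proved in §§4–7.

## 4. Changing one prime

Let $J$ be a $\mu_3$-variety. The groups $J[\rho]$ and $J^\vee[\rho]$ are exact annihilators under $e_3$. We therefore get a perfect Galois-invariant pairing $(\ ,\ ):J[\rho]\times J^\vee[\rho]\to\mathbb Z/3$ from
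$$e_3((\zeta-1)\tilde x,y)=\zeta^{(x,y)}\qquad(3\tilde x=x,\ \zeta\in\mu_3).\tag{2}$$
It is unchanged by twisting, and dual isogenies are adjoint for it.

Let $X,Y$ be cocycles representing classes in ${\rm Sel}(J)$ and ${\rm Sel}(J^\vee)$. We claim that $X\cup Y=0$ in $H^2(k,\mathbb Z/3)$. Over a completion of $K$, formula (2) identifies this class with the Weil cup product of $(\omega-1)X_v$ and $Y$. Both are Kummer classes, so the product vanishes. By the Hasse principle for ${\rm Br}\,K$ the class vanishes over $K$, and hence over $k$.

Choose a cochain $\Gamma:G\to\mathbb Z/3$ with $\partial\Gamma=X\cup Y$, that is,
$$\Gamma(gh)=\Gamma(g)+\Gamma(h)-(X(g),gY(h)).$$
We call $(J,X,Y,\Gamma)$ a *datum*. Attach to it the normal subgroup of $G$
$$N=\{g\in G_K:\ g\text{ acts trivially on }J[\rho],\ X(g)=Y(g)=0\}.$$
We have $\Gamma(gh)=\Gamma(g)+\Gamma(h)$ whenever $g$ or $h$ lies in $N$. So $\Gamma|_N$ is a homomorphism invariant under conjugation by $G$. If $[g,h]=ghg^{-1}h^{-1}$ lies in $N$, then
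$$\Gamma([g,h])=\Gamma(gh)-\Gamma(hg)=(X(h),hY(g))-(X(g),gY(h)).\tag{3}$$

The next result is a version for $\mu_3$-varieties of the variation formulas in [Sm1, KS, Mo].

**Proposition 3.** *There is a universal sign $\kappa$ with the following property. Let $q$ be an inert prime, $\Sigma$ a finite set of places not containing $q$, and $z\in[G,G]$. Suppose given finitely many data, each with $G_{K_q}\subset N$ and $z\in N$.*

*Then there are an inert prime $q'\notin\Sigma\cup\{q\}$ and $u\in k^*$ such that $(u)=q'q^{-1}$ and $u$ is a cube at every place of $\Sigma$. Moreover, for each datum, $X$ and $Y$ are Selmer cocycles for the twists by $u$, and*
$$\langle X,Y\rangle_{J^u}-\langle X,Y\rangle_J=\kappa\,\Gamma(z).$$

*Proof.* Choose a finite Galois extension $F/k$ containing $K$ through which all the modules $J[\rho]$ and all the functions $X,Y,\Gamma$ factor. Enlarge $\Sigma$ to contain the places above $3\infty$, and every place other than $q$ that ramifies in $F$ or is bad for some $J$. Choose a modulus $\mathfrak m$ supported on $\Sigma$ such that $u\equiv1\bmod\mathfrak m$ forces $u$ to be a cube at $\Sigma$. Adjoin the ray class field of $\mathfrak m$ to $F$.

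Let $\sigma\in G_{k_q}$ be a Frobenius element. Choose $q'\notin\Sigma\cup\{q\}$ with Frobenius $\sigma z$ in $F$. Since $z\in[G,G]$, the prime $q'$ is inert and lies in the ray class of $q$. This gives $u$.

The Frobenius of $K_{q'}$ is $(\sigma z)^2=\sigma^2(\sigma^{-1}z\sigma)z$. Hence $G_{K_{q'}}\subset N$ and
$$\Gamma((\sigma z)^2)=\Gamma(\sigma^2)+2\Gamma(z).\tag{4}$$
The classes of $X$ and $Y$ vanish over $K_q$ and $K_{q'}$, and hence over $k_q$ and $k_{q'}$. Twisting by $u$ changes no other local condition. So they remain Selmer classes.

We compare the pairings over $K$, using (CT3) with the same $f$ for $J$ and $J^u$. The twisted coboundary is
$$\partial_uf(g,h)=\partial f(g,h)+(u_g-1)gf(h).$$
By (2), $\partial_uf\cup Y=\partial f\cup Y+u\cup\partial\Gamma$. We may therefore take $\epsilon_u=\epsilon-u\cup\Gamma$. This gives
$$2\big(\langle X,Y\rangle_{J^u}-\langle X,Y\rangle_J\big)=\sum_{v\text{ of }K}{\rm inv}_v\big((X_v-X_v^u)\cup Y+u\cup\Gamma\big).$$

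Above $\Sigma$ the character $u$ is trivial, and we take $X_v^u=X_v$. Away from $\Sigma\cup\{q,q'\}$, all the cochains are inflated from the unramified quotient and have finite coefficients. In both cases the term is zero.

At $q$ and $q'$ we have $Y=0$, and $\Gamma$ is a character. It is unramified at $q'$ by construction. It is unramified at $q$ because it is invariant under $\sigma$, which inverts the order 3 quotient of inertia. By local class field theory, each of these two terms is $\kappa\,v(u)\Gamma({\rm Frob}_v)$ for a universal sign $\kappa$. By (4), their sum is $2\kappa\Gamma(z)$. ∎

## 5. Admissible twists

Fix an adelic point $P$ as in Theorem C. Choose a finite set $S$ of places, containing those above $3\infty$, such that:

- $\mathcal O_S$ is principal and $a,b,c,d\in\mathcal O_S^*$;
- $\mathcal A$ vanishes on $V(k_v)$ for every $v\notin S$;
- if $P$ is separated, some place of $S$ witnesses this.

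Choose a prime $\ell\notin S$ that splits completely in $K(\sqrt[3]{\mathcal O_S^*})$. The idele class group of $k$ is
$$\Big(\prod_{v\in S}k_v^*\times\prod_{v\notin S}\mathcal O_v^*\Big)\Big/\mathcal O_S^*.$$
A nontrivial cubic character of $\mathcal O_\ell^*$ kills $\mathcal O_S^*$. It therefore defines a character $\chi:G\to\mathbb Z/3$ that is ramified exactly at $\ell$ and is trivial at every place of $S$. Choose a uniformizer $t_\ell\in k_\ell$ that is a norm from the local extension defined by $\chi$. This replaces the earlier $t_\ell$.

Let $\mathcal G$ be the Galois group of the maximal abelian extension of $k$ of exponent 3 unramified outside $S\cup\{\ell\}$. Choose a finite set $T_0$ of inert primes outside $S$ whose Frobenius elements generate $\ker\chi\subset\mathcal G$. Then:

> **(∗)** A cubic character that is unramified outside $S\cup\{\ell\}$ and trivial at $T_0$ is a multiple of $\chi$.

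Call $t\in k^*$ *admissible* if there is a finite set $T(t)\supset T_0$ of inert primes outside $S$ such that:

- **(A1)** $t/t_v$ is a cube in $k_v$ for $v\in S\cup\{\ell\}$;
- **(A2)** $v(t)\equiv1\pmod 3$ for $v\in T(t)$, and $3\mid v(t)$ for all other $v\notin S\cup\{\ell\}$;
- **(A3)** $\chi$ is trivial at each prime of $T(t)$;
- **(A4)** $|T(t)\setminus T_0|\ge10$, and $\sum_vr_v(abt)$ is odd.

The primes of $T(t)\setminus T_0$ are called *spare*. Given (A1) and (A2), reciprocity for $\chi\cup t$ says that $\sum_{q\in T(t)}\chi({\rm Frob}_q)=0$. So it suffices to check (A3) at all but one prime.

**Lemma 4.** *Admissible elements exist.*

*Proof.* Form $T_1$ by adding to $T_0$ ten or eleven inert primes outside $S$ at which $\chi$ is trivial. Choose $t_0$ satisfying (A1), with valuation 1 at each prime of $T_1$.

Take a modulus supported on $S'=S\cup\{\ell\}\cup T_1$ such that elements congruent to 1 are cubes at $S'$. In its ray class group modulo cubes, the prime-to-$S'$ part of $(t_0)$ is represented by an inert prime $q_0\notin S'$. Multiplying $t_0$ by a suitable element congruent to 1 gives (A1) and (A2) with $T(t)=T_1\cup\{q_0\}$.

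Reciprocity gives (A3). The choice between ten and eleven primes gives (A4). ∎

Let $t$ be admissible and let $n\in\{A,B\}$. We record three consequences.

First, $\alpha\in{\rm Sel}(A)$ and $\beta\in{\rm Sel}(B)$. At $S$ this follows from (A1). At $\ell$ and $T(t)$ both elements are cubes. Elsewhere they are units and the reduction is good.

Second,
$${\rm Sel}'(n)=\mathbb F_3\chi.\tag{5}$$
The character $\chi$ satisfies the condition at $\ell$ because $n/t_\ell$ is a cube there. It is trivial at $S\cup T(t)$ and unramified elsewhere. Conversely, an element of ${\rm Sel}'(n)$ is unramified outside $S\cup\{\ell\}$ and trivial at $T_0$, so (∗) applies.

Third, for a spare prime $q$ put
$$W_q(n)=\{w\in{\rm Sel}(n):v_q(w)\equiv0\bmod 3\}.$$
This is a complement to the line spanned by $n$. Since $P$ is even, $\sum_v r_v(n)$ is odd for both values of $n$. By (1) and (5), **$W_q(n)$ has even dimension**.

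By (CT2) and (5), the full 3-Selmer group of $E'_n$ fits into an exact sequence
$$0\to\mathbb F_3\chi\to{\rm Sel}_3(E_n')\xrightarrow{\phi'}{\rm Rad}(n)\to0.\tag{6}$$
Define a linear form
$$\lambda_n:{\rm Rad}(n)\to\mathbb F_3,\qquad\lambda_n(w)=\langle\tilde w,\chi\rangle_{E'_n},$$
where $\tilde w$ is any lift of $w$. It is well defined because $\langle\chi,\chi\rangle=0$.

**Lemma 5.** *Suppose that ${\rm Rad}(n)$ has a basis $n,m,\gamma$ with $\lambda_n(m)=0$ and $\lambda_n(\gamma)\ne0$. Then $E_n$ has $3^\infty$-Selmer corank one, and $m$ maps into the maximal divisible subgroup of* Ш$(E_n)[3^\infty]$.

*Proof.* The action of inertia at a prime of $T(t)$ shows that $E_n'(k)[3^\infty]=\mathbb Z/3$. Its Kummer image maps onto the line spanned by $n$ in (6). Hence ${\rm Sel}_{3^\infty}(E_n')[3]$ has basis $\tilde m,\tilde\gamma,\chi$. The radical of the pairing on this space is a line, spanned by $\tilde m+j\chi$ for some $j$.

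Write ${\rm Sel}_{3^\infty}(E_n')=D\oplus M$, with $D$ divisible and $M$ finite. By (CT1), $\dim M[3]$ is even and $D[3]$ lies in the radical. So $D[3]$ has odd dimension and equals the radical. Applying $\phi'$ gives the result. ∎

## 6. First and second variations

### An auxiliary abelian surface

Let each of $n,n'$ be of the form $abt$ or $cdt$ with $t$ admissible. The two values of $t$ may differ. Put $x=n/n'$ and
$$J=J_{n,n'}=(E'_n\times E'_{n'})/\Delta,$$
where $\Delta$ is the diagonal $\mathbb Z/3$. This is a $\mu_3$-variety, and $J^u=J_{nu,n'u}$.

Let $\pi$ be the quotient map. Define $\pi':J\to E_n\times E_{n'}$ by $\pi'\pi=\phi'\times\phi'$. The group $J[\rho]$ consists of the points $\pi(Q,Q')$ where $Q,Q'$ are 3-torsion and $\phi'Q=\phi'Q'$. So there is an exact sequence
$$0\to\mathbb Z/3\xrightarrow{\iota}J[\rho]\xrightarrow{p}\mu_3\to0,$$
with $\iota(r)=\pi(r,0)$ and $p(\pi(Q,Q'))=\phi'Q$.

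**Lemma 6.** *Let $w\in{\rm Rad}(n)\cap{\rm Rad}(n')$.*

1. *There are $X\in{\rm Sel}(J)$ and $Y\in{\rm Sel}(J^\vee)$ with $pX=w$ and $\pi^\vee Y=(\chi,-\chi)$.*
2. *Every such pair satisfies $\langle X,Y\rangle_J=\lambda_n(w)-\lambda_{n'}(w)$.*
3. *Suppose that $q$ is spare for both $n$ and $n'$, and that $3\mid v_q(w)$. Then $G_{K_q}$ acts trivially on $J[\rho]$, and $X,Y$ can be chosen to vanish on $G_{K_q}$.*

*Proof.* (1) By (6), choose Selmer cocycles $\tilde w,\tilde w'$ for $E'_n,E'_{n'}$ lifting the same cocycle $w$. Put $X_0=\pi(\tilde w,\tilde w')$.

By (5) and (CT2), $\chi$ lifts through $\phi$ to Selmer cocycles $\tilde\chi,\tilde\chi'$ with values in $E_n[3]$ and $E_{n'}[3]$. Put $Y=\pi'^\vee(\tilde\chi,-\tilde\chi')$. Since $\pi'(J[\rho])$ is the diagonal of $\mu_3\times\mu_3$, the kernel of $\pi'^\vee$ on $\mu_3\times\mu_3$ is the antidiagonal. This kernel contains the values of $\rho(\tilde\chi,-\tilde\chi')$, so $Y$ takes values in $J^\vee[\rho]$. Finally, $\pi^\vee\pi'^\vee=\phi\times\phi$ gives $\pi^\vee Y=(\chi,-\chi)$.

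(2) For $X_0$ and any $Y$, this is (CT1). Any other $X$ equals $X_0+\iota\eta$, where $\eta$ is a cubic character with $\iota\eta\in{\rm Sel}(J)$.

Outside $S\cup\{\ell\}$, every prime is inert or is good for $J$. So $\eta$ is unramified there. At $v\in T_0$, apply Lemma 1 to $J=(J_{1,n'/n})^n$. It shows that $\iota\eta$ is locally zero. Since $\mu_3(k_v)=1$, so is $\eta$. By (∗), $\eta$ is a multiple of $\chi$. But $\langle\iota\chi,Y\rangle_J=\langle\chi,\chi\rangle_{E'_n}=0$.

(3) The ratio $x$ is a cube in $k_q$. So over $k_q$ the module $J[\rho]$ is isomorphic to $J_{1,1}[\rho]$, on which $G_K$ acts trivially. By Lemma 1, it suffices to make $X$ and $Y$ unramified at $q$.

Since $w$ is unramified, $X$ restricts on inertia to a Frobenius-equivariant homomorphism into $\iota(\mathbb Z/3)$. This is zero because $q$ is inert.

Since $\chi$ is unramified, $Y$ maps inertia into the line $\ker\pi^\vee=\pi'^\vee(\mu_3\times1)$. The Selmer class $\pi'^\vee(n,1)$ takes values in this line and is ramified at $q$. Subtracting a multiple of it makes $Y$ unramified and does not change $\pi^\vee Y$. ∎

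### The variations

**Proposition 7.** *Let $\mathcal T$ be a finite set of admissible elements with a common spare prime $q$, and put $\mathcal N=\{abt,cdt:t\in\mathcal T\}$. Let $H\subset k^*/3$ be a finite subgroup containing $W_q(n)$ and $n/n'$ for all $n,n'\in\mathcal N$.*

**(a)** *Let $\Theta$ be an alternating form on $H$. There is $u$ with $(u)=q'q^{-1}$, where $q'$ avoids any given finite set, such that each $tu$ is admissible with $q'$ in place of $q$. For every $n\in\mathcal N$ we have $W_{q'}(nu)=W_q(n)$, and on this space*
$$\langle\ ,\ \rangle_{nu}=\langle\ ,\ \rangle_n+\Theta.$$

**(b)** *Let $\Phi$ be any bilinear form on $H$. There is $u$ satisfying (a) with $\Theta=0$ such that*
$$\lambda_{nu}(w)-\lambda_{n'u}(w)=\lambda_n(w)-\lambda_{n'}(w)+\Phi(n/n',w)$$
*for all $n,n'\in\mathcal N$ and all $w\in{\rm Rad}(n)\cap{\rm Rad}(n')$ with $3\mid v_q(w)$.*

*Proof.* We apply Proposition 3 with $\Sigma$ containing $S$, $\ell$ and every $T(t)\setminus\{q\}$. For any resulting $u$, each $tu$ is admissible, with (A3) at $q'$ following from reciprocity. The groups $W_q(n)$ and $W_{q'}(nu)$ both consist of classes trivial at $q$ and $q'$, and their other local conditions agree. So they are equal. It remains to choose the data and $z$.

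(a) Take data $(E_n,w,w',\Gamma)$ for all $n\in\mathcal N$ and $w,w'\in W_q(n)$. Each has $G_{K_q}\subset N$. For $g,h\in G_K$ we have $[g,h]\in N$, and (3) gives
$$\Gamma([g,h])=\pm\big(w(h)w'(g)-w(g)w'(h)\big).\tag{7}$$
The sign does not depend on the datum. By Kummer theory, $G_K$ surjects onto ${\rm Hom}(H,\mathbb F_3)$. So a suitable product $z$ of commutators satisfies $\kappa\Gamma(z)=\Theta(w,w')$ for all the data.

(b) Keep the data from (a). For each triple $(n,n',w)$ in the statement, add a datum $(J_{n,n'},X,Y,\Gamma)$ given by Lemma 6(3).

Fix $Q\in E_1'[3]$ with $\phi'Q=\omega\in\mu_3$. The points $\mathbf e_0=\pi((\omega-1)Q,0)$ and $\mathbf e_1=\pi(Q,Q)$ form a basis of $J[\rho]$. Let $\mathbf f_0,\mathbf f_1$ be the dual basis for (2). An element $g\in G_K$ fixes $\mathbf e_0$ and $\mathbf f_1$, and
$$g\mathbf e_1=\mathbf e_1+x(g)\mathbf e_0,\qquad g\mathbf f_0=\mathbf f_0-x(g)\mathbf f_1,$$
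where $x=n/n'$. The conditions $pX=w$ and $\pi^\vee Y=(\chi,-\chi)$ give
$$X(g)\equiv w(g)\mathbf e_1\pmod{\mathbf e_0},\qquad Y(g)\equiv\kappa'\chi(g)\mathbf f_0\pmod{\mathbf f_1}.$$
Here $\kappa'=((\omega-1)Q,\phi(R))=\pm1$ does not depend on the datum.

The nontrivial element of ${\rm Gal}(K/k)$ fixes the nonzero character $\chi|_{G_K}$ and negates the characters coming from $H$. So there is $s\in G_K$ with $\chi(s)=1$ on which all of $H$ vanishes.

If $g_1,g_2$ act by commuting operators, every cocycle $\xi$ satisfies
$$\xi([g_1,g_2])=(g_1-1)\xi(g_2)-(g_2-1)\xi(g_1).$$
Hence, for $g\in G_K$, the element $[g,s]$ acts trivially on $J[\rho]$, and
$$X([g,s])=0,\qquad Y([g,s])=-\kappa'x(g)\mathbf f_1.$$
The same identity shows that $[[g,s],h]\in N$ for every $h\in G_K$. Formula (3) now gives
$$\Gamma([[g,s],h])=-\kappa'\,x(g)\,w(h).$$
For the data from (a), formula (7) shows that $\Gamma([[g,s],h])=0$.

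The forms $(x,w)\mapsto x(g)w(h)$ span the bilinear forms on $H$. So a suitable product $z$ of these triple commutators has $\kappa\Gamma(z)=\Phi(x,w)$ for all the new data, and $\Gamma(z)=0$ for all the old data.

Apply Proposition 3. The pairings on the spaces $W_q(n)$ are unchanged, so each $w$ still lies in ${\rm Rad}(nu)\cap{\rm Rad}(n'u)$. Lemma 6(2), applied to both $J$ and $J^u$, gives the formula. ∎

## 7. Proof of Theorem C

**Step 1: placing the torsors in the radicals.** Take an admissible $t$ and a spare prime $q$. Let $F_1,F_2$ be the pairings on $W_1=W_q(A)$ and $W_2=W_q(B)$. Put $W=W_1+W_2$. Recall that $\alpha\in W_1$ and $\beta\in W_2$.

We claim that $-F_1(\alpha,\cdot)$ and $-F_2(\beta,\cdot)$ extend to linear forms $f_1,f_2$ on $W$ with $f_1(\beta)=-f_2(\alpha)$.

If $\beta\notin W_1$ or $\alpha\notin W_2$, one of these two values can be chosen freely. Otherwise $P$ is not separated, so it is orthogonal to $\mathcal A$. By (A1), $P_v$ lifts to $Z(k_v)$ for each $v\in S$. For $v\notin S$, the set $Z(k_v)$ is nonempty and $\mathcal A$ vanishes on $V(k_v)$. Proposition 2 then gives $F_1(\alpha,\beta)=F_2(\alpha,\beta)$, which proves the claim.

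Since $\alpha,\beta$ are independent, there is an alternating form $\Theta$ on $W$ with $\Theta(\alpha,\cdot)=f_1$ and $\Theta(\beta,\cdot)=f_2$. Then
$$\alpha\in{\rm rad}(F_1+\Theta|_{W_1}),\qquad\beta\in{\rm rad}(F_2+\Theta|_{W_2}).\tag{8}$$

**Step 2: making the radicals small.** Among the forms $\Theta$ satisfying (8), choose one that maximizes the sum of the two ranks. We claim that both radicals have dimension 2.

Suppose that the first radical has image of dimension at least 2 in $W/{\rm span}(\alpha,\beta)$. Choose linear forms $f,f'$ on $W$ that kill $\alpha,\beta$ and are independent on this radical. Replace $\Theta$ by $\Theta+j\,f\wedge f'$ with $j=\pm1$. For either sign, (8) is preserved and the first rank increases by 2.

Now consider the Pfaffian of the second form on a fixed complement of its original radical. It is an affine function of $j\in\mathbb F_3$ and is nonzero at $j=0$. So it is nonzero for at least one of $j=\pm1$. For that sign the second rank does not drop, which contradicts maximality.

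Hence the first radical has dimension at most 3. It contains $\alpha$, and its dimension is even because $\dim W_1$ is even. So it has dimension 2. The same argument applies to the second radical.

Extend $\Theta$ to a suitable $H$, apply Proposition 7(a), and rename $tu$ as $t$. Now ${\rm Rad}(A)$ has a basis $A,\alpha,\gamma_1$, and ${\rm Rad}(B)$ has a basis $B,\beta,\gamma_2$.

**Step 3: a family with the same radicals.** There are at least ten spare primes. So two of them, $q_1$ and $q_2$, give the same pair $(v(\gamma_1),v(\gamma_2))\in\mathbb F_3^2$. Multiply $\gamma_1$ by a power of $A$, and $\gamma_2$ by a power of $B$, so that this pair is zero at both primes. Put
$$U_1={\rm span}(\alpha,\gamma_1),\qquad U_2={\rm span}(\beta,\gamma_2).$$

Apply Proposition 7(a) to $t$ at $q_1$, with $\Theta=0$. It gives infinitely many $x$ with $(x)=q_xq_1^{-1}$ and distinct primes $q_x$. Each $tx$ is admissible and has $q_2$ as a spare prime. Moreover,
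$${\rm Rad}(Ax)={\rm span}(Ax)\oplus U_1,\qquad{\rm Rad}(Bx)={\rm span}(Bx)\oplus U_2.$$
Choose 81 of them, $x_1,\dots,x_{81}$, for which the pair $(\lambda_{Ax}|_{U_1},\lambda_{Bx}|_{U_2})$ has the same value $(\mu_1,\mu_2)$.

The elements $\delta,x_1,\dots,x_{81}$ are independent in $k^*/3$. This follows from their valuations at the primes $q_{x_i}$ and the assumption that $\delta$ is not a cube.

**Step 4: the second variation.** Let $\tau_1$ be a nonzero linear form on $U_1$ that kills $\alpha$. Let $\tau_2$ be a nonzero linear form on $U_2$ that kills $\beta$.

Take $\mathcal T=\{tx_1,\dots,tx_{81}\}$ and $q=q_2$, and let $H$ also contain every $x_i$. The space $U_1+U_2$ has dimension at most 4, so it carries at most 81 linear forms. By the independence just noted, there is a bilinear form $\Phi$ on $H$ such that:

- $\Phi(\delta,\cdot)=(\tau_1-\tau_2)-(\mu_1-\mu_2)$ on $U_1\cap U_2$;
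- $\Phi(x_1,\cdot)=0$;
- every linear form on $U_1+U_2$ is the restriction of some $\Phi(x_i,\cdot)$.

Let $u$ be given by Proposition 7(b). Put $\nu_1=\lambda_{Ax_1u}|_{U_1}$ and $\nu_2=\lambda_{Bx_1u}|_{U_2}$.

The formula for the pair $(Ax_1,Bx_1)$ gives $\nu_1-\nu_2=\tau_1-\tau_2$ on $U_1\cap U_2$. So $\tau_1-\nu_1$ and $\tau_2-\nu_2$ glue to a linear form on $U_1+U_2$. This form is the restriction of $\Phi(x_i,\cdot)$ for some $i$. The formulas for the pairs $(Ax_i,Ax_1)$ and $(Bx_i,Bx_1)$ then give
$$\lambda_{Ax_iu}|_{U_1}=\nu_1+\Phi(x_i,\cdot)=\tau_1,\qquad\lambda_{Bx_iu}|_{U_2}=\nu_2+\Phi(x_i,\cdot)=\tau_2.$$

Since $\Theta=0$ in this last change, the two radicals have bases $Ax_iu,\alpha,\gamma_1$ and $Bx_iu,\beta,\gamma_2$. Lemma 5 applies to both. So $tx_iu$ satisfies the conclusions of Theorem C. ∎

## 8. Proofs of Theorems A and B

We first dispose of the surfaces excluded from Theorem C. If $\alpha$ or $\beta$ is a cube, $V$ has an obvious rational point. If $\alpha\beta$, $\alpha/\beta$ or $\delta$ is a cube, we are in Selmer's case. After permuting the variables, $\alpha\beta$ is a cube, so some $D_r$ is a Galois-stable triple of skew lines. Contracting it gives a del Pezzo surface of degree 6. Such surfaces satisfy the Hasse principle [Ma], and hence so does $V$.

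We may therefore assume that $\alpha,\beta$ are independent and that $\delta$ is not a cube.

**Proof of Theorem A.** Choose an adelic point orthogonal to $\mathcal A$. Choose a quadratic extension $k'\ne K$ of $k$ that is split at all primes above 3 and at all primes where some coefficient is not a unit. Then $\omega\notin k'$. The assumptions on $\alpha,\beta,\delta$ persist, since $k^*/3\to k'^*/3$ is injective.

The induced adelic point over $k'$ is still orthogonal to $\mathcal A$. It is even, because each possibly nonzero term of the parity sum now occurs twice. Theorem C and Fin($k'$) give a point of $V(k')$.

If this point is not defined over $k$, join it to its conjugate. The resulting $k$-line either lies in $V$ or meets $V$ in a residual $k$-point. ∎

**Proof of Theorem B.** We apply Theorem C over $\mathbb Q$. The notions *even* and *separated* are unaffected by scaling the equation, by swapping the coefficients on one side, or by swapping the two sides. We may use these operations separately at each prime. A class $t_p$ comes from a point of $V(\mathbb Q_p)$ whenever both curves $C_i^{t_p}$ have $\mathbb Q_p$-points, since those points are then Zariski dense.

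(1) Suppose that $V$ is everywhere locally soluble. At a prime $p$ of type I, we may assume that $a,b,c$ are units and $3\nmid v_p(d)$.

The value $t_p=c$ occurs, because $C_1^c$ has good reduction and $C_2^c$ has an obvious point. For this value, $\beta\notin L_p(abt_p)$. If $p\equiv2\pmod3$, its term in the parity sum is odd.

If $p\equiv2\pmod 3$, the value $t_p=d$ also occurs, because $\alpha$ is a cube in $\mathbb Q_p$. Its term in the parity sum is zero.

So one type I prime congruent to 2 modulo 3 lets us choose the parity, while the other type I prime makes the adelic point separated. Theorem C applies.

For the density statement, fix $p\ne 3$. The integer quadruples with $v_p(abcd)=1$ have density $\frac4p(1-\frac1p)^4$, and for them $p$ has type I. These conditions are independent over any finite set of primes. The sum of their densities over $p\equiv2\pmod3$ diverges. So almost every quadruple satisfies at least two of them.

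(2) Order the coefficients so that, after scaling, $a,b$ are units at $p$ and $v_p(c)\equiv v_p(d)\equiv j\not\equiv0\pmod 3$. Then $\alpha$ and $\beta$ are cubes in $\mathbb Q_p$. So every $t_p$ occurs, and $\mathcal A$ is constant on $V(\mathbb Q_p)$ by Proposition 2.

The parity term at $p$ is odd if $v_p(t_p)\equiv0$, and is zero if $v_p(t_p)\equiv2j$. Hence an adelic point orthogonal to $\mathcal A$ can be made even by changing only its component at $p$. Theorem C applies.

(3) Let $\sum_{i=1}^ma_ix_i^3$ be everywhere locally soluble, with $m\ge5$. We may assume that the $a_i$ are nonzero integers. Put $g=\sum_{i\ge4}a_ix_i^3$.

At each prime dividing $3a_1a_2a_3$, choose a local zero of the form with $g\ne0$. This is possible because local points are Zariski dense. Also choose two primes congruent to 2 modulo 3 that divide no $a_i$. Modulo each of them, $a_4x^3+a_5$ has a simple root, so $g$ takes a value of valuation 1 there.

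By weak approximation, there is $\mathbf r\in\mathbb Q^{m-3}$ such that $g(\mathbf r)$ lies in the chosen cube class at each of these primes. The surface
$$a_1x_1^3+a_2x_2^3+a_3x_3^3+g(\mathbf r)y^3=0$$
has points at the primes dividing $3a_1a_2a_3$ by construction. At every other place, the curve $y=0$ has a point. The surface has two type I primes congruent to 2 modulo 3, so it has a rational point by (1). Then $(x_1,x_2,x_3,y\mathbf r)$ is a nontrivial zero of the form. ∎
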